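# Mixed Packing and Covering Semidefinite Programs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mixed packing and covering semidefinite program (SDP) asks for nonnegative weights under which one sum of positive semidefinite matrices is bounded from above and another from below. Width-independent algorithms with nearly linear running time are known when only the upper bound is a matrix inequality. We give a randomized $(1+\epsilon)$-approximation algorithm for the general problem, with no commutativity assumption. For fixed $\epsilon$ and $m\ge n$ dense matrices of order $n$, it uses $mn^{2+o(1)}\operatorname{polylog} m$ arithmetic operations, which is almost linear in the input size. For factored matrices of total rank $N\ge n$, it uses $\tilde O(Nn^{\omega-1})$ operations, where $\omega$ is the matrix multiplication exponent. Neither bound depends on a width, a condition number or a bit length, and the solution has $O(n\log n/\epsilon^2)$ nonzero weights. The algorithm runs a logarithmic-potential method through a binary tree of Gaussian sketches.

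## 1 Introduction

### 1.1 Mixed Packing and Covering SDPs

Let $\mathbb S^n_+$ be the cone of real positive semidefinite matrices of order $n$, and write $U\bullet V:=\operatorname{Tr}(U^\top V)$. We are given $B,C_1,\dots,C_m\in\mathbb S_+^{n_c}$ and $D,P_1,\dots,P_m\in\mathbb S_+^{n_p}$. Put $n:=n_c+n_p$, $C(y):=\sum_{i=1}^m y_iC_i$ and $P(y):=\sum_{i=1}^m y_iP_i$. We study the pair

$$z^*=\max\{z:\ C(y)\succeq zB,\ \ P(y)\preceq D,\ \ y\ge0\},\tag{Mixed}$$

$$\min\{D\bullet Y:\ C_i\bullet X\le P_i\bullet Y\ \ \forall i\in[m],\ \ B\bullet X=1,\ \ X,Y\succeq0\},\tag{Dual}$$

under the following nondegeneracy assumption.

**(A)** $D\succ0$, $\sum_iC_i\succ0$, $B\ne0$, and $P_i\neq0$ for all $i$.

Feasible solutions satisfy $z\le C(y)\bullet X\le P(y)\bullet Y\le D\bullet Y$. A feasible pair is *$\epsilon$-optimal* if $D\bullet Y\le(1+\epsilon)z$, and *$\eta$-sparse* if $y$ has at most $\eta$ nonzero entries. We call the case $n_p=1$ *covering* and the case $n_c=1$ *packing*. These are the pairs of types I and II, respectively, of Elbassioni and Makino [EM18].

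The input is *dense* if the matrices are listed entry by entry. It is *factored* if each $C_i$ and $P_i$ is given as a product $UV^\top$. In that case $N$ denotes $n$ plus the total number of columns of the factors.

Time is the number of exact operations on real numbers: arithmetic, comparisons, square roots, rounding to a power of two, and drawing uniform or Gaussian variables. We do not analyze bit complexity. The notation $\tilde O$ hides powers of $\log(mn/\epsilon)$, and $O^*$ also hides powers of $1/\epsilon$.

We fix a constant $\omega\in(2,5/2]$ such that matrices of order $n$ can be multiplied in time $O(n^\omega)$. Any $\omega>9/4$ in this range will do [Ope26]. By block recursion, inversion, Cholesky factorization and testing positive definiteness have the same cost. Let $\mathcal M(n)\ge n^2$ be the time needed to multiply an $n\times n$ matrix by an $n\times\lceil\sqrt n\rceil$ matrix. It was recently proved that $\mathcal M(n)=n^{2+o(1)}$ [Uzn26, ABZ26]. Earlier methods give $O(n^{2.05})$ [LG12].

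### 1.2 Reduction to Homogeneous Form

Assume $\epsilon\le1/8$. The *decision problem* is to find one of the following:

- **(D1)** $y\ge0$ with $C(y)\succ(1-\epsilon)B$ and $P(y)\prec(1+7\epsilon)D$;
- **(D2)** $X,Y\succeq0$ with $C_i\bullet X\le P_i\bullet Y$ for all $i$, and $D\bullet Y<B\bullet X$.

Appendix A obtains a sparse $O(\epsilon)$-optimal pair from $\tilde O(1)$ expected runs of any algorithm that solves the decision problem with probability at least $1/2$.

To treat the two constraints alike, define the block-diagonal matrices

$$G_0:=0\oplus D,\quad H_0:=B\oplus0,\qquad G_i:=C_i\oplus0,\quad H_i:=0\oplus P_i\quad(i\in[m]),$$

$$A_i:=G_i-(1-\epsilon)H_i,\qquad Q_i:=G_i+H_i\ne0\qquad(0\le i\le m).$$

For $y=(y_0,\dots,y_m)$, let $A(y):=\sum_{i=0}^my_iA_i$ and $Q(y):=\sum_{i=0}^my_iQ_i$. Finally, let

$$u_i:=\frac1{m\,(D^{-1}\bullet P_i)}\quad(i\in[m]),\qquad S_0:=C(u)\oplus D.$$

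Then $P(u)\preceq D$ and $S_0\succ0$. The algorithm chooses its steps with the following oracle.

**Oracle$(Z)$.** Given $Z\in\mathbb S_+^n$, return an index $i\in\{0,\dots,m\}$ with $G_i\bullet Z\ge(1-\epsilon/2)H_i\bullet Z$, or answer "none". The latter is allowed only if $G_i\bullet Z<H_i\bullet Z$ for all $i$.

If the answer is "none", the two diagonal blocks of $Z$ satisfy (D2).

### 1.3 Main Result and Related Work

We compute an $O(n\log n/\epsilon^2)$-sparse $\epsilon$-optimal pair in expected time

- $O^*\big((m+n)\,n^{2+o(1)}\big)$ for dense input (Theorem 2);
- $\tilde O\big(Nn^{\omega-1}\epsilon^{-2}+Nn\,\epsilon^{-2\omega}\big)$ for factored input (Theorem 1).

For fixed $\epsilon$ and $m\ge n$, the first bound is optimal up to subpolynomial factors (Remark 1). For $N=O(n)$ the second is $\tilde O(n^\omega)$. This is the natural target, since covering contains the problem of testing a matrix for singularity [JLL+20].

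Packing SDPs have width-independent algorithms with polylogarithmically many iterations [JY11, ALO16, PTZ16]. The extension to mixed SDPs was posed as a problem in [PTZ16, MRWZ16]. Jambulapati, Lee, Li, Padmanabhan and Tian [JLL+20] announced such an extension, but later reported an error in their iteration bound. Theorem 2 attains the total work that such an algorithm would have on dense input with $m\ge n$, up to a factor $n^{o(1)}\operatorname{poly}(\log m,1/\epsilon)$.

The work closest to ours is [EM18], which extends the logarithmic potential of [GKPV01] to both pure problems. It takes about $n/\epsilon^2$ steps, each with a matrix inversion and a search over all constraints.

General interior-point methods also apply. They take time about $\sqrt n\,(mn^2+m^\omega+n^\omega)$ [JKL+20]. Song and Zhang improved this to about $n^\omega+n^2m^{3/2}$ for $m\le n$ [SZ26a], and to $n^{3.25+o(1)}$ for $m=\Theta(n)$ [SZ26b]. The bounds of [SZ26b] become almost linear only for $m\ge n^{5/2}$.

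**Table 1.** Running times for $m=\Theta(n)$ and fixed $\epsilon$, up to factors $n^{o(1)}$.

| Paper | Problem | Dense | Rank one | Dependence on $1/\epsilon$ | Dependence on conditioning |
|---|---|---|---|---|---|
| [ALO16, PTZ16] | packing, $D=I$ | $n^3$ (given factors) | $n^2$ | polynomial | none |
| [EM18] | packing or covering | $n^4$ | $n^{\omega+1}$ | polynomial | logarithmic |
| [NN94, JKL+20] | general | $n^{3.5}$ | $n^{\omega+1/2}$ | polylogarithmic | polylogarithmic |
| [SZ26b] | general | $n^{3.25}$ | | polylogarithmic | polylogarithmic |
| This paper | mixed | $n^3$ | $n^\omega$ | polynomial | none |

Our algorithm is sequential, so it does not address the parallel question of [JLL+20]. Its running time is also not linear for sparse input or for $m\ll n$.

Several ingredients have precedents.

- Random projections for evaluating constraints are standard [AK07]. Two-sided Gaussian sketches of indefinite matrices appear in [AN13, SW23], and nested sketches for linear systems in [DMY24].
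- Claim 6 adapts Young's parallel method [You01], using a trace inequality of the kind proved in [ALO16].
- Claim 8 is a variant of the Hutch++ and Nyström++ estimators [MMMW21, PCK22], analyzed as in randomly pivoted Cholesky [CETW25]. Claim 9 is a standard coupling argument.

The main new ingredient is the recursion of Section 2.1, together with the proof that progress made in a sketch transfers back.

## 2 A Recursive Logarithmic Potential Algorithm

### 2.1 Algorithm for Factored Input

**High-level Idea of the Algorithm.** We increase the potential $\ln\det S$, where $S=S_0+A(y)$. A call to Oracle$(S^{-1})$ either proves infeasibility or gives a coordinate along which the potential grows by $\Omega(\epsilon^2)$. A total growth of $\tilde O(n)$ yields a solution. However, each of these $\tilde O(n/\epsilon^2)$ steps works in dimension $n$.

We will show that $s$ consecutive steps can be taken in a random sketch of dimension only $\tilde O(s+\epsilon^{-2})$. Sketching preserves every matrix inequality, so a feasible instance stays feasible. We therefore split the steps into two halves and recurse, roughly halving the dimension each time.

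Write $\Pi[M]:=\Pi M\Pi^\top$, and let $\mathbf 1_i$ be the $i$th unit vector. A *sketch with $d$ rows* is a matrix with independent $N(0,1/d)$ entries. For a sufficiently large absolute constant $c$, set

$$L:=\lceil\log_2n\rceil,\quad\delta:=\frac1{8L},\quad\beta:=1-\delta,\quad\Lambda:=\ln\frac{4mn}\epsilon,$$

$$J:=\Big\lceil\frac{256\Lambda}{\epsilon^2}\Big\rceil,\qquad d_k:=\Big\lceil\frac{c\Lambda}{\delta^2}\big(2^k+\epsilon^{-2}\big)\Big\rceil.$$

> **Algorithm 1.**
> 1. $y\gets0$.
> 2. Repeat $J$ times: find a square $W$ with $W[S_0+A(y)]=I$, and set $y\gets y+\mathrm{Grow}(L,W)$.
> 3. Output $\hat y:=\big(u+(y_1,\dots,y_m)\big)/y_0$.
>
> **Grow$(0,\Pi)$.**
> 1. Call Oracle$(Z)$ with $Z=\Pi^\top\Pi$. If it answers "none", stop the whole algorithm and output the diagonal blocks of $Z$.
> 2. If it returns $i$, return $\tau\mathbf 1_i$, where $\tau$ is the power of two with $\epsilon/16<\tau\,Q_i\bullet Z\le\epsilon/8$.
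>
> **Grow$(k+1,\Pi)$.**
> 1. $y\gets0$.
> 2. Repeat twice:
>    - Find a square $W$ with $W\big[I+\Pi[A(y)]\big]=I$.
>    - If $\Pi$ has at most $d_k$ rows, let $R=I$. Otherwise let $R$ be a fresh sketch with $d_k$ rows.
>    - $y\gets y+\beta\cdot\mathrm{Grow}(k,RW\Pi)$.
> 3. Return $y$.

The algorithm aborts if an operation is undefined. It makes at most $\nu:=J2^L=O(n\Lambda/\epsilon^2)$ oracle calls and draws at most $2\nu$ sketches.

### 2.2 Analysis

**High-level Idea of the Analysis.** A recursive call sees its sketch, and could in principle exploit the errors in it. But a call with $s$ steps has only $(mn)^{O(s)}$ possible outputs. Claims 1 and 2 show that any fixed output is very unlikely to look good in the sketch without being good before sketching. A union bound then covers all outputs. Each level of the recursion loses a factor $1-3\delta$ in progress, so the total loss is constant.

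#### 2.2.1 Some Preliminaries

For symmetric $M$, let $\ell(M):=\ln\det(I+M)$ if $I+M\succ0$, and $\ell(M):=-\infty$ otherwise. This function is concave and monotone. Since $\lambda/(1+\lambda)\le\ln(1+\lambda)$,

$$\operatorname{Tr}(I+K)^{-1}\ge d-\ell(K)\qquad\text{for }K\in\mathbb S^d_+.\tag{1}$$

**Fact 1.** *Let $r\sim N(0,I_d/d)$, $0\preceq E\preceq I$ and $\zeta:=r^\top Er$, so that $\mathbb E\zeta=\operatorname{Tr}E/d$. Then $\mathbb E\,e^{t(\zeta-\mathbb E\zeta)}\le e^{2t^2/d}$ for $|t|\le d/4$. For $0<s\le1$, each of the events $\pm(\zeta-\mathbb E\zeta)>s$ has probability at most $e^{-s^2d/8}$.*

*Proof.* Put $a_j:=2t\lambda_j(E)/d\in[-\frac12,\frac12]$. The logarithm of the expectation is $\frac12\sum_j(-\ln(1-a_j)-a_j)\le\frac12\sum_ja_j^2\le2t^2/d$. For the tails, take $t=\pm sd/4$. ∎

In the next two claims, $Q\succeq0$ and $M\preceq Q$ are fixed symmetric matrices of order at most $n$, and $g,h>0$. The matrix $R$ is a sketch with columns $r_j$ and with $d$ rows, where

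$$d\ge\frac{32}\delta\max\Big\{h,\frac{h^2}g\Big\}.\tag{2}$$

**Claim 1.** *With probability at least $1-ne^{-\delta^2d/32}$, the inequality $\ell(R[Q])\le h$ implies $\ell(Q)\le h/\beta$.*

*Proof.* By rotation invariance, we may assume $Q=\operatorname{diag}(\lambda_j)$. Let $K_j:=\sum_{l\le j}\lambda_lr_lr_l^\top$ and $\zeta_j:=r_j^\top(I+K_{j-1})^{-1}r_j$. The matrix determinant lemma gives $\ell(R[Q])=\sum_j\ln(1+\lambda_j\zeta_j)$.

The vector $r_j$ is independent of $K_{j-1}$. By Fact 1 and (1), with the stated probability, $\zeta_j\ge1-\ell(K_{j-1})/d-\delta/2$ for all $j$. If also $\ell(R[Q])\le h$, then $\ell(K_{j-1})\le h\le\delta d/2$, so $\zeta_j\ge\beta$. Hence $h\ge\sum_j\ln(1+\beta\lambda_j)\ge\beta\,\ell(Q)$. ∎

**Claim 2.** *Suppose $\ell(Q)\le2h$. With probability at least $1-ne^{-\delta^2d/512}-e^{-\delta^2dg/8}$, the inequality $\ell(R[M])\ge g$ implies $\ell(\beta M)\ge(1-3\delta)g$.*

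*Proof.* We may assume $M=\operatorname{diag}(\lambda_j)$. Call $j$ positive if $\lambda_j\ge0$ and negative otherwise. By Weyl's monotonicity theorem, $\sum_{j\text{ pos.}}\ln(1+\lambda_j)\le\ell(Q)\le2h$. Define

$$K:=\sum_{j\text{ pos.}}\lambda_jr_jr_j^\top,\qquad E:=(I+K)^{-1},\qquad w:=\frac{\operatorname{Tr}E}d,\qquad \zeta_j:=\begin{cases}\|r_j\|^2&j\text{ positive},\\ r_j^\top Er_j&j\text{ negative}.\end{cases}$$

The negative columns are independent of $E$. By Fact 1, except with probability $ne^{-\delta^2d/512}$, we have $\zeta_j\le2$ for all positive $j$ and $\zeta_j\ge w-\delta/8$ for all negative $j$. Suppose that this event holds and that $\ell(R[M])\ge g$.

*Step 1: reduction to scalars.* Let $V_+$ and $V_-$ have the columns $\sqrt{|\lambda_j|}\,r_j$, for positive and negative $j$ respectively. Hadamard's inequality gives

$$\ell(K)=\ln\det(I+V_+^\top V_+)\le\sum_{j\text{ pos.}}\ln(1+\lambda_j\zeta_j)\le4h.$$

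By (1) and (2), $1-w\le4h/d\le\delta/8$. Thus $\zeta_j\ge1-\delta/4$ for negative $j$.

Since $I+R[M]=I+K-V_-V_-^\top$ is positive definite, so is $I-V_-^\top EV_-$. The diagonal entries of the latter matrix are $1+\lambda_j\zeta_j$. Applying Hadamard's inequality again,

$$g\le\ell(R[M])=\ell(K)+\ln\det(I-V_-^\top EV_-)\le\sum_j\ln(1+\lambda_j\zeta_j).\tag{3}$$

In particular,

$$\sum_{j\text{ neg.}}|\lambda_j|\zeta_j\le4h.\tag{4}$$

Moreover, $1+\beta\lambda_j\ge1+\lambda_j\zeta_j>0$ for negative $j$. So if the fixed matrix $I+\beta M$ is not positive definite, our suppositions are contradictory and the claim is proved. Assume from now on that $I+\beta M\succ0$.

*Step 2: linearization.* Put $x_j:=\beta\lambda_j/(1+\beta\lambda_j)<1$ and $\psi(x):=-x-\ln(1-x)$. The numbers $x_j$ are not random, and $\psi(x_j)=\ln(1+\beta\lambda_j)-x_j$. We have $\psi(x)\ge x^2/2$ for $x\ge0$ and $\psi(x)\ge x^2/(2+2|x|)$ for $x<0$. Hence $\psi(x)\ge\frac14\min\{x^2,|x|\}$.

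By concavity, $\beta\ln(1+\lambda_j\zeta_j)\le\beta\ln(1+\beta\lambda_j)+x_j(\zeta_j-\beta)$. Summing over $j$ and using (3),

$$\beta g\le\ell(\beta M)+\sum_j\big(x_j(\zeta_j-1)-\delta\psi(x_j)\big).\tag{5}$$

A term with $x_j<-1$ is nonpositive, because $x_j(\zeta_j-1)\le\delta|x_j|/4\le\delta\psi(x_j)$. Let $\mathcal J:=\{j:|x_j|\le1\}$ index the remaining terms.

*Step 3: the remaining terms.* Let $\bar\zeta_j:=1$ for positive $j$ and $\bar\zeta_j:=w$ for negative $j$. Put $\Xi:=\sum_{j\in\mathcal J}x_j(\zeta_j-\bar\zeta_j)$ and $t:=\delta d/8$. Under the unconditioned distribution of $R$, apply Fact 1 first to the negative columns, given the positive ones, and then to the positive columns. This gives

$$\mathbb E\,e^{t\Xi}\le\exp\Big(\frac{2t^2}d\sum_{\mathcal J}x_j^2\Big)=\exp\Big(t\cdot\frac\delta4\sum_{\mathcal J}x_j^2\Big).$$

By Markov's inequality, except with probability $e^{-t\delta g}=e^{-\delta^2dg/8}$, we have $\Xi\le\delta\sum_{\mathcal J}\psi(x_j)+\delta g$.

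For negative $j\in\mathcal J$ we have $1+\beta\lambda_j\ge\frac12$, and so $|x_j|\le2|\lambda_j|\zeta_j$. By (4) and (2),

$$\sum_{\mathcal J}x_j(\bar\zeta_j-1)=(1-w)\sum_{j\in\mathcal J\text{ neg.}}|x_j|\le\frac{4h}d\cdot8h\le\delta g.$$

The sum in (5) is therefore at most $2\delta g$, which proves the claim. ∎

#### 2.2.2 Progress per Iteration

Define $g_k:=2^k(1-3\delta)^k\epsilon^2/128$ and $h_k:=2^k\beta^{-k}\epsilon/8$. For $k\le L$, Bernoulli's inequality gives

$$g_k\ge2^k\epsilon^2/256,\qquad h_k\le2^k\epsilon/4.\tag{6}$$

Call $y$ *$k$-good for $\Pi$* if $y=\beta^k\sum_{t=1}^{2^k}\tau_t\mathbf 1_{i_t}$, where the $\tau_t$ are integer powers of two, and

- **(G1)** $\ell(\Pi[A(y)])\ge g_k$;
- **(G2)** $\ell(\Pi[Q(y)])\le h_k$;
- **(G3)** $\big|\ln\big(\tau_t\operatorname{Tr}\Pi[Q_{i_t}]/\epsilon\big)\big|\le3\cdot2^k$ for all $t$.

Consider a recursive call $\mathrm{Grow}(k,RT)$, where $T=W\Pi$, and let $q_i:=\operatorname{Tr}T[Q_i]$. Call $R$ *faithful* if

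- **(F1)** $q_i/2\le\operatorname{Tr}\,(RT)[Q_i]\le2q_i$ for all $i$;
- **(F2)** every $y$ that is $k$-good for $RT$ satisfies $\ell(\beta\,T[A(y)])\ge(1-3\delta)g_k$ and $\ell(T[Q(y)])\le h_k/\beta$.

**Claim 3.** *With probability at least $3/4$, every matrix $R$ used by the algorithm is faithful.*

*Proof.* The matrix $R=I$ is faithful by the concavity of $\ell$. Otherwise, condition on the run up to the moment when $R$ is drawn. This fixes $T$. Applying Fact 1 in an eigenbasis of each $T[Q_i]$ shows that (F1) fails with probability at most $2(m+1)ne^{-d_k/32}$.

Let $\mathcal Y$ be the set of vectors $\beta^k\sum_{t=1}^{2^k}\tau_t\mathbf 1_{i_t}$ in which each $\tau_t$ is a power of two with $|\ln(\tau_tq_{i_t}/\epsilon)|\le4\cdot2^k$. This set does not depend on $R$. Each index admits at most $13\cdot2^k\le13n$ such powers, so $|\mathcal Y|\le(26mn)^{2^k}$. If (F1) holds, then by (G3) every vector that is $k$-good for $RT$ lies in $\mathcal Y$.

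Fix $y\in\mathcal Y$, and take $M=T[A(y)]$, $Q=T[Q(y)]$, $g=g_k$ and $h=h_k$. By (6), $h^2/g\le16\cdot2^k$, so (2) holds for $d=d_k$. Use Claim 1 if $\ell(Q)>h/\beta$, and Claim 2 otherwise. In either case, the probability that $y$ is a counterexample to (F2) is at most $2n\exp(-c2^k\Lambda/2048)$, again by (6).

Since $e^\Lambda=4mn/\epsilon$, a union bound shows that for large $c$ the matrix $R$ is unfaithful with probability at most $1/(8\nu)$. There are at most $2\nu$ sketches. ∎

For the next two claims, assume that every $R$ is faithful and that every oracle answer is correct.

**Claim 4.** *The algorithm does not abort in the loop of step 2, and every call $\mathrm{Grow}(k,\Pi)$ that returns does so with a vector that is $k$-good for $\Pi$.*

*Proof.* Every $W$ is invertible. By (F1), every argument $\Pi$ therefore satisfies $\operatorname{Tr}\Pi[Q_i]>0$ for all $i$. We use induction on $k$.

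Let $k=0$. The ratio $(a-(1-\epsilon)b)/(a+b)$ increases with $a/b$, and it is at least $\epsilon/4$ when $a/b=1-\epsilon/2$. Hence the returned index satisfies $A_i\bullet Z\ge\frac\epsilon4Q_i\bullet Z$. Put $s:=\tau\,Q_i\bullet Z\in(\epsilon/16,\epsilon/8]$ and $M:=\tau\,\Pi[A_i]$. The nuclear norm of $M$ is at most $s$. Using $\ln(1+x)\ge x-x^2$ for $|x|\le\frac12$,

$$\ell(M)\ge\operatorname{Tr}M-\|M\|_F^2\ge s(\epsilon/4-s)\ge\epsilon^2/128.$$

This is (G1). Condition (G2) follows from $\ell(\tau\,\Pi[Q_i])\le s$, and (G3) from $\ln16<3$.

Now consider $\mathrm{Grow}(k+1,\Pi)$. Let $y'$ and $y''$ be the results of its two recursive calls, so that $y=\beta(y'+y'')$. In the first call $W$ is orthogonal. Thus, by induction and (F2), the matrices

$$S:=I+\beta\,\Pi[A(y')]\ \preceq\ \bar S:=I+\beta\,\Pi[Q(y')]$$

satisfy $S\succ0$, $\ln\det S\ge(1-3\delta)g_k$ and $\ln\det\bar S\le h_k/\beta$. In particular, the matrix $W$ of the second call exists, and $W^\top W=S^{-1}$.

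Let $T=W\Pi$. Applying (F2) to the second call gives

$$\ell(\Pi[A(y)])=\ln\det S+\ell(\beta\,T[A(y'')])\ge2(1-3\delta)g_k=g_{k+1}.$$

For (G2), put $K:=\beta\,\Pi[Q(y'')]$. Since $\bar S^{-1}\preceq S^{-1}$,

$$\ell(\Pi[Q(y)])=\ln\det\bar S+\ell(K^{1/2}\bar S^{-1}K^{1/2})\le\ln\det\bar S+\ell(W[K])\le2h_k/\beta=h_{k+1}.$$

For (G3), the eigenvalues of $S$ that exceed $1$ have product at most $\det\bar S\le e^{2^k}$, while $\det S\ge1$. So all eigenvalues of $S$ lie in $[e^{-2^k},e^{2^k}]$. Hence $\operatorname{Tr}T[Q_i]=S^{-1}\bullet\Pi[Q_i]$ is within a factor $e^{2^k}$ of $\operatorname{Tr}\Pi[Q_i]$. Together with (F1), this bounds the quantity in (G3) by $3\cdot2^k+\ln2+2^k\le3\cdot2^{k+1}$.

Finally, (G1) at level $L$ keeps $S_0+A(y)$ positive definite in the main loop. ∎

#### 2.2.3 Primal Dual Feasibility

**Claim 5.** *Algorithm 1 outputs either a pair satisfying (D2), or a vector with $C(\hat y)\succ(1-\epsilon)B$ and $P(\hat y)\prec(1+4\epsilon)D$.*

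*Proof.* Suppose the oracle never answers "none". By Claim 4 and (6), the final matrix

$$S:=S_0+A(y)=\big(C(u)+C(y)-(1-\epsilon)y_0B\big)\oplus\big((1+y_0)D-(1-\epsilon)P(y)\big)$$

is positive definite, and $\ln\det S-\ln\det S_0\ge Jg_L\ge n\Lambda$.

Suppose $y_0<1/\epsilon$. Taking the inner product of the second block with $D^{-1}$ gives $y_i\,(D^{-1}\bullet P_i)\le2n/\epsilon$, that is, $y_i\le(2mn/\epsilon)u_i$ for $i\in[m]$. Then $S\preceq(3mn/\epsilon)S_0$, which contradicts the growth of the determinant.

So $y_0\ge1/\epsilon$. The first block now gives $C(\hat y)\succ(1-\epsilon)B$. The second gives $P(\hat y)\prec\big(\frac{1+\epsilon}{1-\epsilon}+\epsilon\big)D\preceq(1+4\epsilon)D$. ∎

#### 2.2.4 Running Time

At level $k$ the matrix $\Pi$ has $\rho_k:=\min\{n,d_k\}$ rows, and there are at most $\nu2^{-k}$ calls. Put

$$\mathcal C:=\nu\sum_{k=0}^L2^{-k}\rho_k^{\omega-1}=\tilde O\big(n^{\omega-1}\epsilon^{-2}+n\,\epsilon^{-2\omega}\big).$$

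Say that a vector $a\in\mathbb R^n$ is *carried* if every call receives $\Pi a$ along with $\Pi$. A call passes $\Pi a$ to a child by multiplying it by $RW$. For $N'\ge n$ vectors, splitting into square blocks does this in time $O(N'\rho_k^{\omega-1})$ at level $k$. This also covers computing $W$ and $RW\Pi$. Carrying $N'\geq n$ vectors therefore costs $O(N'\mathcal C)$ in total.

For factored input, write $B=BI^\top$ and $D=DI^\top$, and carry all $O(N)$ columns of the factors, padded with zeros. Then $\Pi[A(y)]$ is a product of a $\rho_k\times O(N)$ and an $O(N)\times\rho_k$ matrix, which costs $O(N\rho_k^{\omega-1})$. The identity $UV^\top\bullet Z=(\Pi U)\bullet(\Pi V)$ implements the oracle exactly in time $O(N\rho_0)$, without forming $Z$. Claims 3 and 5 and Appendix A now give the following.

**Theorem 1.** *For factored input, an $O(n\log n/\epsilon^2)$-sparse $\epsilon$-optimal pair for (Mixed)–(Dual) can be computed in expected time $\tilde O\big(Nn^{\omega-1}\epsilon^{-2}+Nn\,\epsilon^{-2\omega}\big)$.*

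### 2.3 Algorithm for Dense Input

**High-level Idea of the Algorithm.** Carrying $n$ columns for every matrix would cost about $mn^\omega$. However, only the oracle needs to see all the matrices, and it needs only estimates. We replace each matrix, for this purpose alone, by a random surrogate of rank about $\sqrt n$. Such a surrogate exists when the smallest eigenvalue is not far below the average eigenvalue. We arrange this by adding a small multiple of a reference matrix, chosen so that the perturbation is harmless.

Let $v$ and $\kappa$ be given by Claim 6 below. Put $F:=C(v)$ and $\sigma:=\epsilon/\kappa$, and define

$$C_i':=C_i+\frac\sigma n(F^{-1}\bullet C_i)F,\qquad P_i':=P_i+\frac\sigma n(D^{-1}\bullet P_i)D,\qquad D':=(1+\sigma)D.\tag{7}$$

A *test* for $i\in[m]$ consists of $\lceil c\Lambda\rceil$ independent surrogates for each of $C_i'$ and $P_i'$, as given by Claim 8. On a query $Z$ with diagonal blocks $X$ and $Y$, it takes the medians $\hat c$ and $\hat p$ of the resulting estimates of $C_i'\bullet X$ and $P_i'\bullet Y$. It *fires* if $\hat c\ge(1-\epsilon/4)\hat p$.

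> **Algorithm 2.**
> 1. Form the instance (7), and draw a test for each $i\in[m]$.
> 2. Run Algorithm 1 on this instance, with the following oracle.
>    - If $D'\bullet Y\ge B\bullet X$, return $0$.
>    - Otherwise, return the least $i$ whose test fires, and replace that test by a fresh one.
>    - If no test fires, answer "none".
> 3. Convert the output as in Claim 7.

The steps of Algorithm 1 still use the exact matrices (7).

### 2.4 Analysis

#### 2.4.1 Some Preliminaries

**Claim 6.** *In time $\tilde O(mn^2+n^\omega)$ one can find $v>0$ with $P(v)\preceq D$ such that $C(v)^{-1}\bullet C(y)\le\kappa n$ for all $y\ge0$ with $P(y)\preceq D$. Here $100\le\kappa=O(\log^2(mn))$.*

*Proof.* We describe the case $D=I$. In general, apply the same procedure to the matrices $W[P_i]$, where $W[D]=I$. These need not be formed, since $Y\bullet W[P_i]=W^\top[Y]\bullet P_i$.

Let $p$ be the least positive integer with $e^p\ge16mnp^2$. Start from $x=u$ and perform $4p^2$ rounds. In each round, multiply by $1+1/p$ all coordinates $x_i$ with

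$$C(x)^{-1}\bullet C_i>P(x)^{p-1}\bullet P_i.$$

We first bound the growth of $\operatorname{Tr}P(x)^p$. Let $\Delta$ be the increment in one round. Put $E:=P(\Delta)$, $K_t:=P(x)+tE$ and $f(t):=\operatorname{Tr}K_t^p$ for $t\in[0,1]$. Restrict all matrices to the range of $P(x)$. Since $E\preceq K_t/p$, we have $EK_t^{-1}E\preceq E/p$. In an eigenbasis of $K_t$, with eigenvalues $\lambda_a$,

$$f''(t)=p\sum_{a,b}E_{ab}^2\sum_{j=0}^{p-2}\lambda_a^j\lambda_b^{p-2-j}\le p(p-1)\operatorname{Tr}\big(K_t^{p-1}EK_t^{-1}E\big)\le f'(t).$$

The first inequality uses $\lambda_a^j\lambda_b^{p-2-j}+\lambda_b^j\lambda_a^{p-2-j}\le\lambda_a^{p-1}/\lambda_b+\lambda_b^{p-1}/\lambda_a$. It follows that

$$f(1)-f(0)\le ef'(0)=ep\,P(x)^{p-1}\bullet P(\Delta)\le ep\,C(x)^{-1}\bullet C(\Delta)\le en.$$

Initially $\operatorname{Tr}P(u)^p\le1$. So $\operatorname{Tr}P(x)^p\le16np^2\le e^p$ throughout, and $P(x)\preceq eI$.

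Consequently $x_i/u_i\le emn\le e^p$. Since $1+1/p\ge e^{1/(2p)}$, each coordinate is raised in at most $2p^2$ rounds, and is left unchanged in at least half of the rounds. Let $x^t$ be the vector at the start of round $t$, and let $x$ be the final vector. As $C(x)^{-1}\preceq C(x^t)^{-1}$, we get for every $i$

$$C(x)^{-1}\bullet C_i\le\frac1{2p^2}\sum_tP(x^t)^{p-1}\bullet P_i.$$

If $y\ge0$ and $P(y)\preceq I$, this gives

$$C(x)^{-1}\bullet C(y)\le2\max_t\operatorname{Tr}P(x^t)^{p-1}\le2(n+16np^2).$$

Take $v:=x/e$ and $\kappa:=100p^2$. ∎

**Claim 7.** *An output as in Claim 5 for the instance (7) yields (D1) or (D2) for the original instance.*

*Proof.* Suppose $C'(y)\succ(1-\epsilon)B$ and $P'(y)\prec(1+4\epsilon)D'$. Then $P(y)\prec(1+5\epsilon)D\preceq2D$. By Claim 6, $C'(y)\preceq C(y)+2\epsilon F=C(y+2\epsilon v)$. So $y+2\epsilon v$ satisfies (D1).

Suppose instead that $(X,Y)$ satisfies (D2) for (7). Put $Y':=Y+\frac\sigma n(D\bullet Y)D^{-1}$. Then

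$$C_i\bullet X\le C_i'\bullet X\le P_i'\bullet Y=P_i\bullet Y',\qquad D\bullet Y'\le D'\bullet Y<B\bullet X.$$

So $(X,Y')$ satisfies (D2). ∎

#### 2.4.2 Correctness of the Oracle

Let $s:=\lceil56\sqrt{n/\sigma}/\epsilon\rceil=O^*(\sqrt n)$.

**Claim 8.** *Let $K$ be one of the matrices $C_i'$ or $P_i'$. After $O(n^\omega)$ preprocessing shared by all these matrices, one can draw in time $O^*(\mathcal M(n))$ a surrogate $\hat K=UV^\top$, with at most $2s$ columns in each factor, such that for every fixed $X\succeq0$,*

$$\Pr\Big[\,|\hat K\bullet X-K\bullet X|\le\frac\epsilon8\,K\bullet X\Big]\ge\frac34.$$

*Proof.* Consider $K=C_i'$, and assume first that $F=I$. By (7),

$$K\succeq\frac\sigma{2n}(\operatorname{Tr}K)\,I.\tag{8}$$

If $K=0$ or $n_c\le s$, take $\hat K=K$. Otherwise $K\succ0$. Let $\gamma_1,\dots,\gamma_s$ be independent standard Gaussian vectors, and let $\Omega_j$ have the columns $\gamma_1,\dots,\gamma_j$. Put $E_0:=K$ and

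$$E_j:=K-K\Omega_j(\Omega_j^\top K\Omega_j)^{-1}\Omega_j^\top K\succeq0.$$

These are successive Schur complements. Hence $E_j-E_{j+1}=E_j\gamma\gamma^\top E_j/(\gamma^\top E_j\gamma)$, where $\gamma=\gamma_{j+1}$.

Condition on $E_j$, and let $\gamma(a)$ be the coordinates of $\gamma$ in an eigenbasis of $E_j$. By sign symmetry, the expectation of $E_j-E_{j+1}$ is diagonal in this basis. By Cauchy–Schwarz,

$$\mathbb E\,\frac{\gamma(a)^2}{\gamma^\top E_j\gamma}\ge\frac1{\mathbb E[\gamma(a)^2\,\gamma^\top E_j\gamma]}\ge\frac1{3\operatorname{Tr}K}.$$

Thus $\mathbb E[E_j-E_{j+1}]\succeq\mathbb E[E_j^2]/(3\operatorname{Tr}K)$. Choose $j$ uniformly from $\{0,\dots,s-1\}$, and put $E:=E_j$. Telescoping gives

$$\mathbb E[E^2]\preceq\frac{3\operatorname{Tr}K}s\,K.$$

Let $\Theta$ be an independent standard Gaussian matrix with $s$ columns, and set

$$\hat K:=(K-E)+\tfrac1sE\Theta\Theta^\top.$$

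Given $E$, the estimate $\hat K\bullet X$ has mean $K\bullet X$ and variance at most $\frac2s\|XE\|_F^2=\frac2sE^2\bullet X^2$. Using $X^2\preceq(\operatorname{Tr}X)X$ and (8),

$$\mathbb E(\hat K\bullet X-K\bullet X)^2\le\frac6{s^2}(\operatorname{Tr}K)(\operatorname{Tr}X)\,K\bullet X\le\frac{12n}{\sigma s^2}(K\bullet X)^2.$$

Chebyshev's inequality gives the stated probability. Computing the factors takes a constant number of products of an $n_c\times n_c$ matrix by at most $s$ columns, and $O(ns^2)$ further operations. This is $O^*(\mathcal M(n))$.

For general $F$, precompute $W$ and $W^{-1}$ with $W[F]=I$. Apply the construction to $W[K]$, and multiply both factors by $W^{-1}$. The matrix $W[K]$ is never formed: each product with it is computed as three products of the same shape. For $P_i'$, use $D$ in place of $F$. ∎

**Claim 9.** *With probability at least $3/4$, all oracle answers in Algorithm 2 are correct.*

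*Proof.* Call a test *accurate* on a query if both medians have relative error at most $\epsilon/8$. By Claim 8 and the Chernoff bound, a test is inaccurate on a fixed query with probability at most $1/(4m\nu^2)$, for large $c$.

Imagine that $\nu$ tests for each index are drawn in advance, and fix one of them. Consider the modified run in which this test is treated as never firing. Its at most $\nu$ queries are independent of the test. So the test is accurate on all of them, except with probability $1/(4m\nu)$.

The real run makes the same queries up to and including the first one on which this test supplies the answer. After that, the test is discarded. A union bound over the $m\nu$ tests shows that, with probability at least $3/4$, every test is accurate whenever it is consulted.

An accurate test that fires implies $C_i'\bullet X\ge(1-\epsilon/2)P_i'\bullet Y$. An accurate test that does not fire implies $C_i'\bullet X<P_i'\bullet Y$. These are the conditions required of the oracle. ∎

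By Claims 3, 5, 7 and 9, Algorithm 2 solves the decision problem with probability at least $1/2$.

#### 2.4.3 Running Time

Recall that $\nu=O^*(n)$, $\mathcal C=O^*(n^{\omega-1})$ and $\omega\le5/2$. The costs are as follows.

1. Claim 6, forming (7), and forming and factoring $S_0+A(y)$ in the main loop take $O^*(mn^2+n^\omega)$.
2. At most $m+\nu$ tests are drawn, in total time $O^*((m+n)\mathcal M(n))$.
3. We carry the $O^*(m\sqrt n)$ columns of the current tests, and evaluate the tests from them as in Section 2.2.4. This takes $O^*((m\sqrt n+n)\,\mathcal C)=O^*(mn^2+n^\omega)$.
4. While the first child of a call at level $k$ runs, at most $2^{k-1}\le\rho_k$ tests are replaced. Before starting its second child, the call multiplies their new columns by its own $\Pi$. Splitting into square blocks, this takes $O^*(n^{3/2}\rho_k^{\omega-1})$. The total is $O^*(n^{3/2}\mathcal C)=O^*(n^3)$.
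5. A call at level $k\ge1$ forms $\Pi[A(y)]$ from at most $2^{k-1}$ dense matrices. A call at level $0$ computes three inner products exactly. Either takes $O(\rho_kn^2)$, and the total is $O\big(\nu n^2\sum_k2^{-k}\rho_k\big)=O^*(n^3)$.

Together with Appendix A, this proves the main result.

**Theorem 2.** *For dense input, an $O(n\log n/\epsilon^2)$-sparse $\epsilon$-optimal pair for (Mixed)–(Dual) can be computed in expected time*

$$O^*\big((m+n)\,\mathcal M(n)\big)=(m+n)\,n^{2+o(1)}\operatorname{poly}(\log m,1/\epsilon).$$

**Remark 1.** Even for covering with $\epsilon=1/2$, one must read $\Omega(mn^2)$ entries. Take $P_i=D=1$, $B=I$ and $C_i=I-(1-\eta)\mathbf 1\mathbf 1^\top/n_c$, where $\mathbf 1$ is the all-ones vector. Then $z^*=\eta$. Adding $n_c\eta$ to one symmetric pair of off-diagonal entries of one $C_i$ raises its least eigenvalue to $3\eta-O(n^2\eta^2)$. For small $\eta$, an algorithm must therefore detect whether any such pair was changed.

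## 3 Applications

### 3.1 Covering SDPs and E-Optimal Design

Take $P_i=b_i>0$ and $D=1$. From an $\epsilon$-optimal pair we get $y/z$ and $X/Y$, which are feasible for

$$\min\{b^\top y:\ C(y)\succeq B,\ y\ge0\}\qquad\text{and}\qquad\max\{B\bullet X:\ C_i\bullet X\le b_i\ \forall i,\ X\succeq0\},$$

and whose values are within a factor $1+\epsilon$. This is the type I pair of [EM18]. For dense input with $m\ge n$ and fixed $\epsilon$, Theorem 2 lowers their bound from about $mn^3$ to about $mn^2$, and removes its dependence on the bit length. The choice $C_i=a_ia_i^\top$, $B=I$ and $b_i=1$ in Theorem 1 gives E-optimal design.

**Corollary 1.** *Let $a_1,\dots,a_m$ span $\mathbb R^n$. A probability vector $y$ that maximizes $\lambda_{\min}(\sum_iy_ia_ia_i^\top)$ within a factor $1+\epsilon$ can be found in expected time $O^*(mn^{\omega-1})$.*

### 3.2 Optimal Diagonal Preconditioning

Let $K\succ0$, and take $B=D=K$ and $C_i=P_i=\mathbf 1_i\mathbf 1_i^\top$. The constraints become $zK\preceq\operatorname{diag}(y)\preceq K$. So $1/z^*$ is the least condition number attainable by a symmetric diagonal scaling of $K$. The algorithm of [JLM+23] takes time $\operatorname{nnz}(K)$ times a polynomial in this condition number. Theorem 1 gives a bound that is independent of it.

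**Corollary 2.** *For every positive definite matrix of order $n$, a diagonal scaling whose condition number is within a factor $1+\epsilon$ of the optimum can be found in expected time $O^*(n^\omega)$.*

## Appendix A. Reduction to the Decision Problem

Apart from the calls to the decision algorithm, each step below takes time $\tilde O(mn^2+n^\omega+n/\epsilon^2)$ for dense input and $\tilde O(Nn^{\omega-1}+n/\epsilon^2)$ for factored input. This includes checking (D1) and (D2). We repeat each run until its answer passes the check.

**Binary search.** Put $z_0:=1/(C(u)^{-1}\bullet B)$. Then $(u,z_0)$ is feasible. Every feasible $y$ satisfies $y\le mn\,u$. Taking the inner product of the covering constraint with $C(u)^{-1}$ therefore gives $z^*\le mn^2z_0$.

Consider the decision problem with $zB$ in place of $B$. After scaling, an answer (D1) gives a solution of (Mixed) with value $(1-\epsilon)z/(1+7\epsilon)>z/3$. An answer (D2) gives a solution of (Dual) with value less than $z$. So the answer must be (D1) at $z=z_0$, and (D2) at $z\ge3mn^2z_0$.

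Binary search on the grid $z_0(1+\epsilon)^j$ finds consecutive points with answers (D1) and (D2), using $\tilde O(1)$ runs. They give an $O(\epsilon)$-optimal pair with $C(y)\succ0$.

**Sparsification.** We use the matrix Chernoff bound [Tro12, Theorem 1.1] in the following form. Let $\Sigma$ be a sum of independent positive semidefinite matrices of order at most $n$, each of norm at most $\lambda$.

- If $\lambda_{\min}(\mathbb E\Sigma)=1$, then $\Pr[\lambda_{\min}(\Sigma)\le1-\epsilon]\le ne^{-\epsilon^2/(2\lambda)}$.
- If $\lambda_{\max}(\mathbb E\Sigma)=1$, then $\Pr[\lambda_{\max}(\Sigma)\ge1+\epsilon]\le ne^{-\epsilon^2/(3\lambda)}$.

Let $K_i:=y_i\big(C(y)^{-1/2}[C_i]\oplus D^{-1/2}[P_i]\big)$. Then $\sum_iK_i\preceq I$, with equality in the first block. Draw $t$ indices independently with probabilities $\pi_i$ proportional to

$$\operatorname{Tr}K_i=y_i\big(C(y)^{-1}\bullet C_i+D^{-1}\bullet P_i\big).$$

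Starting from $\tilde y=0$, add $y_i/(t\pi_i)$ to $\tilde y_i$ for each draw of $i$. Each summand $K_i/(t\pi_i)$ has norm at most $n/t$. So for a suitable $t=O(n\log n/\epsilon^2)$, with probability at least $1/2$,

$$C(\tilde y)\succ(1-\epsilon)C(y)\qquad\text{and}\qquad P(\tilde y)\prec(1+\epsilon)D.$$

We repeat until this holds, and replace $(y,z)$ by $\big(\tilde y,(1-\epsilon)z\big)/(1+\epsilon)$. Dividing $\epsilon$ by a constant at the outset makes the final pair $\epsilon$-optimal.

## References

[ABZ26] A. Amanov, M. van den Berg, J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054.

[AK07] S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.

[ALO16] Z. Allen-Zhu, Y. T. Lee, L. Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. SODA 2016.

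[AN13] A. Andoni, H. L. Nguyen. Eigenvalues of a matrix in the streaming model. SODA 2013.

[CETW25] Y. Chen, E. N. Epperly, J. A. Tropp, R. J. Webber. Randomly pivoted Cholesky: practical approximation of a kernel matrix with few entry evaluations. Comm. Pure Appl. Math., 2025.

[DMY24] M. Dereziński, C. Musco, J. Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv:2405.05865.

[EM18] K. Elbassioni, K. Makino. Finding sparse solutions for packing and covering semidefinite programs. arXiv, 2018. Journal version with W. Najy, SIAM J. Optim., 2022.

[GKPV01] M. D. Grigoriadis, L. G. Khachiyan, L. Porkolab, J. Villavicencio. Approximate max-min resource sharing for structured concave optimization. SIAM J. Optim., 2001.

[JKL+20] H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan, Z. Song. A faster interior point method for semidefinite programming. FOCS 2020.

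[JLL+20] A. Jambulapati, Y. T. Lee, J. Li, S. Padmanabhan, K. Tian. Positive semidefinite programming: mixed, parallel, and width-independent. arXiv:2002.04830, with a note on the error.

[JLM+23] A. Jambulapati, J. Li, C. Musco, K. Shiragur, A. Sidford, K. Tian. Structured semidefinite programming for recovering structured preconditioners. NeurIPS 2023.

[JY11] R. Jain, P. Yao. A parallel approximation algorithm for positive semidefinite programming. FOCS 2011.

[LG12] F. Le Gall. Faster algorithms for rectangular matrix multiplication. FOCS 2012.

[MMMW21] R. A. Meyer, C. Musco, C. Musco, D. P. Woodruff. Hutch++: optimal stochastic trace estimation. SOSA 2021.

[MRWZ16] M. W. Mahoney, S. Rao, D. Wang, P. Zhang. Approximating the solution to mixed packing and covering LPs in parallel $\tilde O(\epsilon^{-3})$ time. ICALP 2016.

[NN94] Y. Nesterov, A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming.* SIAM, 1994.

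[Ope26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.

[PCK22] D. Persson, A. Cortinovis, D. Kressner. Improved variants of the Hutch++ algorithm for trace estimation. SIAM J. Matrix Anal. Appl., 2022.

[PTZ16] R. Peng, K. Tangwongsan, P. Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.

[SW23] W. Swartworth, D. P. Woodruff. Optimal eigenvalue approximation via sketching. STOC 2023.

[SZ26a] Z. Song, R. Zhang. A matrix Lee–Sidford barrier and faster semidefinite programming. arXiv:2611.30757.

[SZ26b] Z. Song, R. Zhang. Semidefinite programming faster than $n^{3.5}$. arXiv:2612.33657.

[Tro12] J. A. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.

[Uzn26] P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.

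[You01] N. E. Young. Sequential and parallel algorithms for mixed packing and covering. FOCS 2001.
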